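\documentclass[12pt]{article}
\usepackage{amssymb,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\qed}{\hfill$\square$\medskip}
\DeclareMathOperator*{\ave}{ave}
\newcommand{\hb}{\bar h}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\Ha}{\mathcal H}
\newcommand{\Le}{\mathcal L}
\newcommand{\Pa}{\mathcal P}
\newcommand{\Sa}{\mathcal S}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathcal V}
\newcommand{\W}{\mathcal W}
\newcommand{\E}{{\rm E}}
\newcommand{\La}{{\rm La}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Counting Poset-free Families}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For a finite poset $P$, let $\La(n,P)$ be the maximum size of a $P$-free
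family in $2^{[n]}$. We prove that, unless $P$ is an antichain, the number of
$P$-free families is $2^{(1+o(1))\La(n,P)}$. We also find the threshold above
which the largest $P$-free subfamily of a $q$-random family has size
$(1+o(1))q\La(n,P)$, and we describe what happens below it. For connected $P$
we obtain supersaturation bounds of the correct order. All results hold for
both weak and induced subposets. They answer three problems of Gerbner, Nagy,
Patk\'os and Vizer, with the true extremal number in place of its conjectured
value, which is now known to be wrong. The main step is to show that near the
middle of the Boolean lattice the Lubell function method loses nothing, even
for families that contain a few copies of $P$.
\end{abstract}

\section{Introduction}

How many families of subsets of $[n]:=\{1,\ldots,n\}$ avoid a given poset $P$?
For the two-element chain this is Dedekind's problem of counting antichains.
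Kleitman~\cite{Kle} showed in 1969 that the subfamilies of one largest
antichain already account for the logarithm of the answer, asymptotically. We
prove the same for every poset that has a comparable pair. This is the
counterpart for posets of the Erd\H os--Frankl--R\"odl theorem on $H$-free
graphs~\cite{EFR}. We also prove a counterpart of the random Tur\'an theorem
of Conlon and Gowers~\cite{CG} and Schacht~\cite{Sch}. The statements and
their history are in Section 2.

For graphs, such results start from supersaturation, which comes from
averaging over small subgraphs. In the Boolean lattice a $P$-free family has
vanishing density, and a small random subcube usually misses it. We average
over full chains instead, following the Lubell function method that Griggs, Li
and Lu~\cite{GLL} developed for diamonds. Section 3 describes the method and
states a converse to it: a large Lubell function forces a large family in a
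smaller Boolean lattice.

In Section 4 we deduce the main results from this converse. Its own proof is
longer and occupies Section 5. We close with some open questions.

\section{Background and Main Results}

A family $\T\subseteq2^{[n]}$ is a {\em weak copy} of $P$ if there is a
bijection $\phi\colon P\to\T$ such that $u\le v$ implies
$\phi(u)\subseteq\phi(v)$. It is an {\em induced copy} if $\phi$ can be chosen
so that the converse holds as well. Throughout the paper we fix one of these
two meanings for the word {\em copy}; every statement and proof applies to
both. A family is {\em $P$-free} if it contains no copy of $P$, and $\La(n,P)$
is the maximum size of such a family in $2^{[n]}$. We write
\[
p:=|P|,\qquad N=N_n:=\binom n{\lfloor n/2\rfloor}.
\]
We always assume that $P$ is not an antichain, so that $p\ge2$ and
$\La(n,P)\ge N$. Also $\La(n,P)=O(N)$, which for induced copies is a theorem
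of Methuku and P\'alv\"olgyi~\cite{MP}. Let $\Pa(n,q)$ be the random family
that contains each subset of $[n]$ independently with probability $q$.

Let $e(P)$ be the largest number of consecutive levels whose union is always
$P$-free. It was long conjectured that $\La(n,P)\sim e(P)N$. Gerbner, Nagy,
Patk\'os and Vizer~\cite{GNPV} proposed three strengthenings: that there are
$2^{(e(P)+o(1))N}$ $P$-free families, that the extremal result transfers to
$\Pa(n,q)$ above a threshold which is a rational power of $n$, and that larger
families contain many copies of $P$. The conjectured value of $\La(n,P)$ was
then disproved, by Ellis, Ivan and Leader~\cite{EIL} for Boolean lattices of
dimension at least four and by Tompkins~\cite{Tom} for the diamond. This
leaves the three problems with $\La(n,P)$ in place of $e(P)N$.

They have been solved for special posets. For the two-element chain, the
random problem was settled by Balogh, Mycroft and Treglown~\cite{BMT} and by
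Collares and Morris~\cite{CM}. Tree posets were treated by Balogh, Garcia and
Wigal~\cite{BGW} and by Jiang, Longbrake, Spiro and Yepremyan~\cite{JLSY}.
Two general results are closest to ours. Jiang, Longbrake and
Yepremyan~\cite{JLY} proved that there are $2^{O(\La(n,P))}$ induced-$P$-free
families. Ai, Liu and Song~\cite{ALS} obtained the sharp exponent for a
restricted problem, in which $P$ is graded of height $h$ and the families are
confined to $h$ consecutive middle levels. We obtain the sharp exponent with
no restriction on the poset or on the levels.

\begin{theorem}\label{count}
For every finite poset $P$ that is not an antichain, the number of $P$-free
families in $2^{[n]}$ is $2^{(1+o(1))\La(n,P)}$.
\end{theorem}

In a sparse random family some copies of $P$ can be destroyed at no cost, and
we need to say which. The {\em dimension} of a family $\T$ is
$\dim\T:=|\bigcup\T\setminus\bigcap\T|$. Given a function
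$f\colon\{2,\ldots,p\}\to[0,\infty)$, call a copy of $P$ {\em $f$-spread} if
every subfamily of $j\ge2$ of its sets has dimension at least $f(j)$. Let
$\La_f(n,P)$ be the maximum size of a family with no $f$-spread copy.
Corollary~\ref{cor} will show that
\[
\pi_f:=\lim_{n\to\infty}\La_f(n,P)/N
\]
exists and is finite. For $f=0$ we write $\pi(P)$. For $f(j)=\alpha(j-1)$ we
write {\em $\alpha$-spread} and $\pi_\alpha$. The ratios $\dim\T/(|\T|-1)$
also govern the results of~\cite{ALS,JLY}.

Let $0=\alpha_0<\alpha_1<\cdots$ be the nonnegative fractions with denominator
at most $p-1$. The sequence $\pi_{\alpha_i}$ is nondecreasing. Every copy is
$\alpha_1$-spread, so $\pi_{\alpha_1}=\pi(P)$. Comparable sets in
$\lceil\alpha\rceil$ consecutive levels differ in fewer than $\alpha$
elements, so $\pi_\alpha\ge\lceil\alpha\rceil$. Hence there is a largest
$\alpha_i$ with $\pi_{\alpha_i}=\pi(P)$, which we denote by $\theta(P)$.

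\begin{theorem}\label{random}
Let $X$ be the maximum size of a $P$-free subfamily of $\Pa(n,q)$. The
following hold with probability tending to $1$.

(1) If $qn^{\theta(P)}\to\infty$, then $X=(1+o(1))q\La(n,P)$.

(2) If $qn^{\theta(P)}\to0$ and $qN\to\infty$, then $X\ge(1+c)q\La(n,P)$,
where $c=c(P)>0$.

(3) If $qn^{\alpha_i}\to\infty$ and $qn^{\alpha_{i-1}}\to0$ for some $i\ge1$,
then $X=(\pi_{\alpha_i}+o(1))qN$.
\end{theorem}

For the two-element chain we have $\pi_\alpha=\lceil\alpha\rceil$, and (3)
becomes the theorem of~\cite{BMT}.

For supersaturation, let $c_x$ be the value of $\pi_f$ when $f(p)=x$ and
$f(j)=0$ for $j<p$. Then $\pi(P)=c_1\le c_2\le\cdots$. If $P$ is connected,
then its copies in $k$ consecutive levels have dimension less than $kp$, and
so $c_x\to\infty$. For connected $P$ the next result therefore covers every
$c>\pi(P)$ outside a discrete set.

\begin{theorem}\label{super}
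Let $x\ge1$ be an integer and $c_x<c<c_{x+1}$. The minimum number of copies of
$P$ in a family of at least $cN$ subsets of $[n]$ is $\Theta(n^xN)$.
\end{theorem}

The exponents can sometimes be found without knowing $\pi(P)$. Consider weak
copies of the diamond $\D_2$, for which $2.147<\pi(\D_2)<2.208$
\cite{GMT,Tom}. Every diamond is $\frac23$-spread and has dimension at least
$2$, and the diamonds in three consecutive levels have dimension exactly $2$.
Thus $\pi_\alpha\ge3$ for $\alpha>\frac23$, and $c_2=\pi(\D_2)<3\le c_3$. We
get $\theta(\D_2)=\frac23$. For $\pi(\D_2)<c<3$, the minimum number of
diamonds among $cN$ sets is $\Theta(n^2N)$.

\section{The Lubell Function}

Order $[n]$ uniformly at random as $x_1,\ldots,x_n$, and put
$W_t:=\{x_1,\ldots,x_t\}$. The sets $W_0,\ldots,W_n$ form a random full chain.
The {\em Lubell function}~\cite{GLL,Lub} of a family $\F$ is
\[
\hb(\F):=\E\,|\{t: W_t\in\F\}|=\sum_{A\in\F}1\Big/\binom n{|A|}.
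\]
Thus $|\F|\le\hb(\F)N$. Griggs, Li and Lu bound $\hb(\F)$ by partitioning the
full chains according to where they first, or first and last, meet $\F$. They
point out that very small and very large sets can make $\hb(\F)$ too large for
the purpose, and they suggest discarding them.

Accordingly, call a set $A$ {\em central} if $\binom n{|A|}\ge N/n^2$, and
call a family central if all its members are. Only $O(N/n)$ sets are not
central. For large $n$, central sets have size within $n^{2/3}$ of $n/2$.

Even a central family can have $\hb(\F)$ well above $|\F|/N$. Give half of the
elements weight $1$ and the others weight $2$. The central sets of weight
$\lfloor 3n/4\rfloor$ form an antichain with $\hb(\F)\to2/3$ and
$|\F|/N\to\sqrt{2/5}$. The gap arises because the family is spread over about
$\sqrt n$ levels. We will close such gaps by cutting a family into pieces and
reassembling them in fewer levels. Three definitions are needed.

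First, for $I\subseteq[n]$ let $y(I):=\{x_{n+1-i}:i\in I\}$. The {\em random
bundle} of order $M$ is
\[
\Gamma_M:=\{W_t\cup y(I): 0\le t\le n-M,\ I\subseteq[M]\}.
\]
It consists of $2^M$ parallel chains, and each of them is a segment of a
uniformly random full chain.

Second, a {\em lift} of $\G\subseteq2^{[m]}$ is a family
$\{\phi(I)\cup\psi(I):I\in\G\}$, where $\phi\colon[m]\to[n]$ is an injection,
the sets $\psi(I)$ are disjoint from $\phi([m])$, and
$\psi(I)\subseteq\psi(I')$ whenever $I\subseteq I'$ are in $\G$. A lift is
isomorphic to $\G$ as a poset, and lifting does not decrease the dimension of
any subfamily. So an $f$-spread copy lifts to an $f$-spread copy.

Third, for a positive integer $\beta$, call $\F\subseteq2^{[n]}$
{\em $\beta$-sparse} if there is a graph on $\F$ of maximum degree at most
$n^\beta$ such that every induced copy of $P$ in $\F$ contains an edge.

\begin{theorem}\label{lift}
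Fix $\beta$, and for each $n$ in an infinite set let $\F_n\subseteq2^{[n]}$ be
central and $\beta$-sparse.

(1) The sequence $\hb(\F_n)$ is bounded.

(2) Suppose that $\hb(\F_n)\ge\lambda>\lambda'>0$ for all $n$. Then for every
sufficiently large $m$ there are an integer $M$ and a family
$\G\subseteq2^{[m]}$ with $|\G|\ge\lambda'N_m$ such that
\[
\limsup_{n\to\infty}\ \Pr(\F_n\cap\Gamma_M\mbox{ contains a lift of }\G)>0.
\]
\end{theorem}

We postpone the proof to Section 5 and use the theorem in the following form.

\begin{corollary}\label{cor}
For every $f$ the limit $\pi_f$ exists and is finite. Moreover, let the
families $\F_n$ be central and $\beta$-sparse, and suppose that for each fixed
$M$ the probability that $\F_n\cap\Gamma_M$ contains an $f$-spread copy tends
to $0$. Then $\limsup\hb(\F_n)\le\pi_f$.
\end{corollary}
{\bf Proof}: Let $\ell:=\liminf\La_f(m,P)/N_m$. Suppose that the $\F_n$ are as
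stated and $\limsup\hb(\F_n)>\lambda'>\ell$. Apply Theorem~\ref{lift}(2) to a
subsequence, with a large $m$ for which $\La_f(m,P)<\lambda'N_m$. Then $\G$
and all its lifts contain $f$-spread copies, a contradiction. So
$\limsup\hb(\F_n)\le\ell$.

Now let $\F_n$ be the central part of a largest family with no $f$-spread
copy. Each copy in $\F_n$ contains two sets that differ in at most $\max f$
elements. Joining all such pairs shows that $\F_n$ is $\beta$-sparse for a
fixed $\beta$. Hence $\limsup\La_f(n,P)/N\le\limsup\hb(\F_n)\le\ell$, and the
middle term is finite by Theorem~\ref{lift}(1).\qed

In particular, the maximum of $\hb(\F)$ over central $P$-free families tends
to $\pi(P)$. To check the hypothesis of the corollary we use a simple
estimate.

\begin{lemma}\label{prob}
Fix $M$, $j$ and a real $d\ge0$. If $\T$ consists of $j$ central sets,
$\dim\T\ge d$ and $A\in\T$, then
$\Pr(\T\subseteq\Gamma_M)=O\big(n^{-d}/\binom n{|A|}\big)$, uniformly in $\T$.
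\end{lemma}
{\bf Proof}: Put $d_1:=|A\setminus\bigcap\T|$ and
$d_2:=|\bigcup\T\setminus A|$, so that $d_1+d_2=\dim\T$. We may assume that
$\T$ lies in some bundle, and then $\dim\T\le2n^{2/3}+2M$. Regard $\T$ as an
ordered tuple. The number of its images under permutations of $[n]$ is at
least
\[
\binom n{|A|}\binom{|A|}{d_1}\binom{n-|A|}{d_2}
=\Omega\left(n^d\binom n{|A|}\right).
\]
All images are equally likely to lie in $\Gamma_M$. A bundle has at most $2^M$
sets of each size, so it contains at most $2^{Mj}$ of the images.\qed

\section{Proofs of Results \ref{count}, \ref{random}, \ref{super}}

We first show that a family with a large Lubell function has many evenly
distributed copies of $P$. The use of a maximal collection with bounded
degrees follows Morris and Saxton~\cite{MS}.

\begin{lemma}\label{balanced}
For all $\alpha,\eps>0$ there is $\delta>0$ such that the following holds for
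large $n$. Let $\F$ be central with $\hb(\F)\ge\pi_\alpha+\eps$, and let
$0<b\le\binom n{|A|}$ for all $A\in\F$. Then there is a collection $\Ha$ of at
least $\delta n^{\alpha(p-1)}b$ copies of $P$ in $\F$ such that, for
$1\le j\le p$, any $j$ sets lie together in at most $2n^{\alpha(p-j)}$ members
of $\Ha$.
\end{lemma}
{\bf Proof}: Let $\Ha$ be a maximal collection of $\alpha$-spread copies in
$\F$ in which any $j$ sets lie together in at most
$\lceil n^{\alpha(p-j)}\rceil$ members. If the lemma fails, there is a
sequence of examples with $n\to\infty$ and $|\Ha|=o(n^{\alpha(p-1)}b)$.

Call a family of $j$ sets {\em saturated} if it attains its bound. The number
of these is at most $2^p|\Ha|/n^{\alpha(p-j)}=o(n^{\alpha(j-1)}b)$. Each is
part of a member of $\Ha$, and so has dimension at least $\alpha(j-1)$. The
members of $\Ha$ are themselves saturated. By maximality, every
$\alpha$-spread copy in $\F$ contains a saturated family.

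Delete the $o(b)$ saturated single sets from $\F$ to get $\F'$. Then
$\hb(\F')\ge\pi_\alpha+\eps-o(1)$. Join two sets of $\F'$ if they lie in a
common member of $\Ha$ or differ in at most $\alpha p$ elements. Every copy in
$\F'$ contains an edge, so $\F'$ is $\beta$-sparse for a fixed $\beta$. By
Lemma~\ref{prob}, for each $M$ the expected number of saturated families in
$\Gamma_M$ is $o(1)$. So $\F'$ contradicts Corollary~\ref{cor}.\qed

We combine this with the container theorem of Balogh, Morris and Samotij.

\begin{theorem}{\rm\cite[Proposition 3.1]{BMS}}\label{bms}
For all $p\ge2$ and $c>0$ there is $\delta'>0$ with the following property.
Let $0<\mu<1$, and let $\Ha$ be a nonempty $p$-uniform hypergraph on $\V$ in
which any $j$ vertices lie in at most $c\mu^{j-1}|\Ha|/|\V|$ edges, for
$1\le j\le p$. Then there is a map $\Psi\colon2^{\V}\to2^{\V}$ such that every
independent set $\F$ has a subset $\Sa$ with
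\[
|\Sa|\le p\mu|\V|,\qquad \F\subseteq\Sa\cup\Psi(\Sa),\qquad
|\Psi(\Sa)|\le(1-\delta')|\V|.
\]
\end{theorem}

For $k\ge0$ let the {\em band} $\Le_k$ consist of the central sets $A$ with
$2^{-k-1}N<\binom n{|A|}\le2^{-k}N$. As in~\cite{BMT}, we build containers in
two stages.

\begin{lemma}\label{containers}
Fix $\alpha,\eps>0$, and let $q\le1$ satisfy $qn^\alpha\to\infty$. For large
$n$ there is a list of pairs $(\Sa,\C)$ of disjoint families such that

(1) every $P$-free $\F$ satisfies $\Sa\subseteq\F\subseteq\Sa\cup\C$ for some
pair;

(2) $|\Sa|=o(qN)$ and $|\C|\le(\pi_\alpha+\eps)N$, uniformly over the list;

(3) the sum of $q^{|\Sa|}$ over the list is at most $e^{o(qN)}$.
\end{lemma}
{\bf Proof}: Given a $P$-free $\F$, start with $\Sa=\emptyset$ and with $\C$
the family of all central sets. A {\em step with exponent $\gamma$} uses a
subfamily $\V\subseteq\C$, chosen by a rule that does not look at $\F$, to
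which Lemma~\ref{balanced} applies with $\gamma$ for $\alpha$ and with
$|\V|=O(b)$. The resulting $\Ha$ satisfies the hypothesis of
Theorem~\ref{bms} with $\mu=n^{-\gamma}$ and $c=O(1)$, and $\F\cap\V$ is
independent in it. We obtain $\Sa'\subseteq\F\cap\V$. Add $\Sa'$ to $\Sa$, and
replace the part $\V$ of $\C$ by $\Psi(\Sa')\setminus\Sa'$.

In the first stage let $\gamma:=\alpha+2$ and $L:=\pi_\gamma+1$. While some
band $\Le_k$ contains at least $\lceil L2^{-k}N\rceil$ members of $\C$, let
$\V$ consist of exactly that many of them. Then $\hb(\V)\ge L$, and we take a
step with $b=2^{-k-1}N$. Each step lowers $\hb(\C)$ by at least a positive
constant, so there are $O(n)$ steps. Afterwards $|\C\cap\Le_k|\le L2^{-k}N$
for all $k$.

Fix $k_0$ with $\sum_{k\ge k_0}L2^{-k}\le\eps/3$. In the second stage let $\V$
be the part of $\C$ in the bands with $k<k_0$, so that $|\V|\le2LN$. While
$|\V|\ge(\pi_\alpha+\eps/3)N$, take a step with exponent $\alpha$ and
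$b=2^{-k_0}N$. There are $O(1)$ such steps. Finally, add all noncentral sets
to $\C$.

List all pairs that can arise. Then (1) holds, and (2) holds because
$|\Sa|=O(n^{-\alpha}N)$. In any one step we have $\mu\le q$, so the sum of
$q^{|\Sa'|}$ over the possible $\Sa'$ is at most
\[
(q/\mu)^{p\mu|\V|}(1+\mu)^{|\V|}=\exp\big(O(\mu N\ln(eq/\mu))\big).
\]
These exponents add up to $O(n^{-\alpha-1}N\ln n)$ in the first stage and to
$O(n^{-\alpha}N\ln(eqn^\alpha))$ in the second. Both are $o(qN)$, which gives
(3).\qed

\noindent{\bf Proof of Theorem~\ref{count}}:

The subfamilies of an extremal family give the lower bound. Apply
Lemma~\ref{containers} with $q=1$ and $\alpha=\alpha_1$. There are $e^{o(N)}$
pairs, and each accounts for at most $2^{(\pi(P)+\eps)N}$ families. Since
$\eps$ is arbitrary and $\La(n,P)\sim\pi(P)N$, the theorem follows.\qed

\noindent{\bf Proof of Theorem~\ref{random}}:

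Suppose that $qn^\alpha\to\infty$, and take the list of
Lemma~\ref{containers}. For one pair, independence and Chernoff's inequality
give
\[
\Pr\big(\Sa\subseteq\Pa(n,q),\ |\C\cap\Pa(n,q)|>(\pi_\alpha+2\eps)qN\big)
\le q^{|\Sa|}e^{-\Omega(qN)}.
\]
The sum over the list is $o(1)$. Hence $X\le(\pi_\alpha+o(1))qN$ with high
probability. Taking $\alpha=\theta(P)$ gives the upper bound in (1). The lower
bound comes from intersecting $\Pa(n,q)$ with an extremal family.

Next suppose that $qn^{\alpha_{i-1}}\to0$ and $qN\to\infty$. We use deletion,
as in~\cite{GNPV}. Let $\F$ be a largest family with no $\alpha_i$-spread
copy. Every copy in $\F$ contains, for some $j\ge2$, a family of $j$ sets of
dimension at most $\alpha_{i-1}(j-1)$. A given set lies in
$O(n^{\alpha_{i-1}(j-1)})$ such families. Their expected number in
$\F\cap\Pa(n,q)$ is therefore
\[
O\Big(qN\sum_{j=2}^p(qn^{\alpha_{i-1}})^{j-1}\Big)=o(qN).
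\]
Deleting a set from each shows that $X\ge(\pi_{\alpha_i}-o(1))qN$ with high
probability. With the upper bound above this proves (3). The case
$\alpha_{i-1}=\theta(P)$ proves (2).\qed

\noindent{\bf Proof of Theorem~\ref{super}}:

Since $c<c_{x+1}$, for large $n$ there is a family of $\lceil cN\rceil$ sets in
which every copy has dimension at most $x$. It contains $O(n^xN)$ copies.

Conversely, suppose that for infinitely many $n$ some family $\F$ of at least
$cN$ sets has $o(n^xN)$ copies. Put $\alpha:=x+3$ and $L:=\pi_\alpha+1$. Then
$|\F\cap\Le_k|\le L2^{-k}N$ for all $k$, since otherwise Lemma~\ref{balanced},
with $b=N/n^2$, gives $\Omega(n^{x+1}N)$ copies. Fix $c'$ with $c_x<c'<c$.
Delete the noncentral sets, the $o(N)$ sets that lie in more than $n^x$
copies, and the bands with $k\ge k_0$. If the constant $k_0$ is large, the
remaining family $\F'$ has $\hb(\F')\ge|\F'|/N\ge c'$. It is $(x+1)$-sparse.
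By Lemma~\ref{prob}, the expected number of its copies of dimension at least
$x$ in $\Gamma_M$ is $o(1)$ for every $M$. This contradicts
Corollary~\ref{cor}.\qed

\section{Proof of Lifting Theorem~\ref{lift}}

We need two lemmas. The first plays the role of the min partition
of~\cite{GLL}. Instead of the first set at which a full chain meets $\F$, we
record the first sets at which it meets each of boundedly many up-sets. The
lemma says that nearly all meetings with $\F$ take place close to these sets.
Its first assertion is Theorem~\ref{lift}(1). For $P$-free families that
assertion was conjectured by Lu and Milans~\cite{LM} and proved by
M\'eroueh~\cite{Mer}, without centrality. As in their work, a few marked
elements are used to make a copy induced.

\begin{lemma}\label{entry}
For every $\beta$ there is $L$, and for every $\beta$ and $\eps>0$ there are
$R$ and $K$, such that the following holds for large $n$. If $\F$ is central
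and $\beta$-sparse, then $\hb(\F)\le L$, and there is an order-preserving map
$\rho\colon2^{[n]}\to\{0,\ldots,R\}$ with
\[
\E\,|\{t: W_t\in\F,\ \rho(W_{t-K})=\rho(W_{t+K})\}|\le\eps.
\]
\end{lemma}
{\bf Proof}: Let $z_1,\ldots,z_p$ be a linear extension of $P$. For an ordered
$p$-set $X=\{u_1,\ldots,u_p\}\subseteq[n]$ put $X(i):=\{u_j:z_j\le z_i\}$.
Let $\U_0:=2^{[n]}$. For $1\le i\le p$, let $\U_i$ consist of the sets $B$ for
which there are at least $pn^\beta$ sets $A$ satisfying
\begin{equation}\label{below}
A\in\F\cap\U_{i-1},\qquad A\cap X=X(i),\qquad A\setminus X\subseteq B.
\end{equation}
Each $\U_i$ is an up-set, and membership in it does not depend on the elements
of $X$. It follows that $\U_i\subseteq\U_{i-1}$.

We claim that $\U_p$ is empty. Otherwise use (\ref{below}) repeatedly to choose
$A_p,\ldots,A_1\in\F$ with $A_i\in\U_{i-1}$, $A_i\cap X=X(i)$ and
$A_1\setminus X\subseteq\cdots\subseteq A_p\setminus X$. There are enough
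choices to keep these sets pairwise nonadjacent in the graph that witnesses
sparseness. But they form an induced copy of $P$, a contradiction. Thus
$\rho_X(B):=\max\{i:B\in\U_i\}$ is an order-preserving map into
$\{0,\ldots,p-1\}$.

Put $s:=p+\beta+2$, $\zeta:=1-2^{-s}$ and $r:=\lceil2^{s+1}\ln n\rceil$, so
that $\zeta^r\le n^{-2}$. Choose, uniformly at random, disjoint sets
$X_1,J_1,\ldots,X_r,J_r$, where each $X_a$ is an ordered $p$-set and
$|J_a|=\beta+2$. Write $\rho_a:=\rho_{X_a}$ and
$V_a:=\bigcup_{b\le a}(X_b\cup J_b)$. Call $A\in\F$ {\em exceptional} if, for
some $a\le r$,
\begin{equation}\label{exc}
A\cap(X_a\cup J_a)=X_a(\rho_a(A)+1)\quad\mbox{and}\quad
\rho_a(A\cup J_a)=\rho_a(A).
\end{equation}

\noindent{\bf Claim 1}: The expected Lubell function of the family of
exceptional sets is $o(1)$.

Fix $a$ and $X_a$, and consider a possible value $B$ of $A\cup J_a$. Let
$i:=\rho_a(B)+1$. Every $A$ that gives this $B$ in (\ref{exc}) satisfies
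(\ref{below}). As $B\notin\U_i$, there are fewer than $pn^\beta$ such $A$. For
each of them, $J_a=B\setminus A$ has probability at most
$1/\binom{n-p}{\beta+2}$, and $1/\binom n{|A|}\le2/\binom n{|B|}$. Summing over
$B$ gives at most $2pn^\beta(n+1)/\binom{n-p}{\beta+2}=O(1/n)$. Summing over
$a$ proves the claim.

\medskip
A {\em $V$-cube} is an interval $[A\setminus V,A\cup V]$. Let $\Phi_a$ be the
union of the $V_a$-cubes on which $\rho_1,\ldots,\rho_a$ are all constant.
Then $2^{[n]}=\Phi_0\supseteq\Phi_1\supseteq\cdots\supseteq\Phi_r$.

\medskip
\noindent{\bf Claim 2}: $\E\,\hb(2^{[n]}\setminus\Phi_a)\le2psa^2$.

Let $v:=as$. The identity $1/\binom nk=(n+1)\int_0^1z^k(1-z)^{n-k}dz$ shows
that a $V_a$-cube whose least member has size $t$ has Lubell function
$\frac{n+1}{n-v+1}/\binom{n-v}t\le2/\binom{n-v}t$. Fix $b\le a$ and condition
on $X_b$. The cubes on which $\rho_b$ is not constant have expected total
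Lubell function at most
\[
2\sum_{t=0}^{n-v}\Pr\big(\rho_b(B_t)\ne\rho_b(B_t\cup(V_a\setminus X_b))\big),
\]
where $B_t$ is a random $t$-subset of $[n]\setminus V_a$. The two sets here are
distributed as the members of sizes $t$ and $t+v-p$ of a random full chain on
$[n]\setminus X_b$. Along a chain $\rho_b$ increases fewer than $p$ times, and
each increase is counted for at most $v$ values of $t$. So the expression is at
most $2pv$. Summing over $b$ proves the claim.

\medskip
Let $\F'$ be $\F$ without its exceptional sets. On a $V_a$-cube inside
$\Phi_a$, the second condition of (\ref{exc}) holds for each index $b\le a$.
So the members of $\F'$ in this cube avoid one prescribed trace on each of $a$
disjoint $s$-sets, and they make up at most a fraction $\zeta^a$ of the cube.
If the cube contains a central set, the numbers $\binom n{|A|}$ vary on it by a
factor of at most $2$, because $|V_a|=O(\ln n)$. Hence $\F'$ has at most a
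fraction $2\zeta^a$ of the Lubell function of the cube.

Now $\Phi_{c-1}\setminus\Phi_c$ is a union of $V_{c-1}$-cubes, and
$\hb(\Phi_r)\le n+1$. The two claims therefore give, for every fixed $a$,
\begin{equation}\label{tail}
\E\,\hb(\F\cap\Phi_a)\le4ps\sum_{c>a}c^2\zeta^{c-1}+o(1).
\end{equation}
The case $a=0$ gives $\hb(\F)\le L$.

Fix $a$ so that (\ref{tail}) is at most $\eps/2$ for large $n$. Put
$\rho:=\rho_1+\cdots+\rho_a$, $R:=ap$, $v:=as$ and $K:=gv$, where
$g:=\lceil4aL/\eps\rceil$. Take the random chain independent of the sets
$X_b,J_b$. Fix $A\in\F$ and $b\le a$, let $t:=|A|$, and condition on $X_b$ and
on $W_t=A$. Let
\[
u:=\Pr\big(\rho_b(A\setminus J)\ne\rho_b(A\cup J')\big),
\]
where $J$ and $J'$ are independent random $v$-subsets of $A$ and of
$[n]\setminus A$. By monotonicity, $\rho_b$ is nonconstant on the $V_a$-cube of
$A$ with probability at most $u+o(1)$. The $K$ steps of the chain on either
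side of $A$ supply $g$ pairs $(J,J')$, whose joint law is within $o(1)$ of
independence in total variation. So $\rho_b(W_{t-K})=\rho_b(W_{t+K})$ has
probability at most $(1-u)^g+o(1)$. These two events are conditionally
independent, and $u(1-u)^g\le1/g$.

Summing over $A$ and $b$, we see that the sets of $\F\setminus\Phi_a$
contribute at most $aL(1/g+o(1))\le\eps/2$ to the expectation in the lemma, on
average over the sets $X_b,J_b$. The sets of $\F\cap\Phi_a$ contribute at most
$\eps/2$. Some choice of the $X_b,J_b$ gives the required $\rho$.\qed

The second lemma does the reassembling. We are given many families in
$2^{[m]}$, each lying near a level set of an order-preserving function. We
superimpose randomly shifted samples of them, and we keep a set only if it lies
above a prescribed number of samples. This is akin to sharpening a threshold by
combining independent monotone functions~\cite{Val}. The outcome is a union of
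mutually unrelated pieces, as in the packings of~\cite{DG,KN}.

\begin{lemma}\label{flat}
Let $K,R$ be positive integers and $0<\eps<1/4$. There is $\eta\in(0,\eps)$
such that the following holds for large $m$. Let $\W$ be the union of
$\Lambda:=\lfloor\eps\sqrt m/R\rfloor$ consecutive levels of $2^{[m]}$ between
$m/2$ and $m/2+\eps\sqrt m$. For each $j$ in a finite set $\Omega$, let
$\sigma_j\colon2^{[m]}\to\mathbb Z$ be order-preserving, and let
$T_j(I)\subseteq\{t\in\mathbb Z:|t+\sigma_j(I)|\le K\}$ for $I\subseteq[m]$.
Suppose there are reals $c$, $\kappa\ge0$, $w\ge0$ and
$w_1,\ldots,w_m\in[w-\eta,w]$ such that

(1) $\ave_j|T_j(I)|\ge\kappa$ for every $I$;

(2) $|\ave_j\sigma_j(I)-c-\sum_{x\in I}w_x|\le1$ for every $I$;

(3) $\ave_j\ave_{I,I'\subseteq[m]}|\sigma_j(I)-\sigma_j(I')|\le\eta^2m$.

\noindent Then there is $\G\subseteq\W$ with
\[
|\G|\ge\left(\frac{(1-\eps)^2\kappa}{w+\eps}-\eps\right)N_m,
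\]
together with labels $(j(I),t(I))$ for $I\in\G$, such that
$t(I)\in T_{j(I)}(I)$ and comparable members of $\G$ have the same label.
\end{lemma}
{\bf Proof}: Let $D:=\lceil(2K+1)/\eps\rceil$, and take an integer $Q$ with
$QD>K+1+\max|\sigma_j(I)|$. For each integer $a$ with $-Q\le a<Q$, choose
$j_a\in\Omega$ and $t_a\in\{aD,\ldots,aD+D-1\}$ uniformly and independently.
Say that $a$ is {\em active} at $I$ if $|t_a+\sigma_{j_a}(I)|\le K$, and
{\em passed} at $I$ if $t_a+\sigma_{j_a}(I)>K$. Let $\nu(I)$ be the number of
indices passed at $I$. Call $I\in\W$ {\em good} if exactly one $a$ is active at
$I$ and this $a$ has $t_a\in T_{j_a}(I)$. In that case give $I$ the label
$(j_a,t_a)$.

Suppose that $I\subseteq I'$ are good and $\nu(I)=\nu(I')$. By monotonicity the
same indices are passed at both. The index active at $I$ is active or passed at
$I'$, so it is active there. Thus $I$ and $I'$ have the same label. It remains
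to find many good sets with one value of $\nu$.

The expected number of indices active at $I$ is $(2K+1)/D\le\eps$. By (1), the
expected number with $t_a\in T_{j_a}(I)$ is at least $\kappa/D$. By
independence, $I\in\W$ is good with probability at least $(1-\eps)\kappa/D$.
Each level of $\W$ has at least $(e^{-2\eps^2}-o(1))N_m\ge(1-\eps)N_m$ sets. So
the expected number of good sets is at least $(1-\eps)^2\kappa\Lambda N_m/D$.

Put $\xi(I):=D\nu(I)-w|I|$. We have
$D\,\E\nu(I)=QD-K-1+\ave_j\sigma_j(I)$. So by (2), $\E\xi(I)$ is within $1$ of
a constant plus $\sum_{x\in I}(w_x-w)$. Hence
\[
\ave_{I,I'}\big(\E\xi(I)-\E\xi(I')\big)^2\le\eta^2m+8.
\]
Also $\nu(I)-\nu(I')$ is a sum of independent terms in $\{-1,0,1\}$. Its
variance is at most the expected number of nonzero terms, which is
$\ave_j|\sigma_j(I)-\sigma_j(I')|/D$. With $\bar\xi:=\ave_I\xi(I)$, condition
(3) now gives
\[
\E\ave_I(\xi(I)-\bar\xi)^2=\frac12\,\E\ave_{I,I'}(\xi(I)-\xi(I'))^2
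\le\frac{(D+1)\eta^2m+8}2\le D\eta^2m
\]
for large $m$. So the expected number of sets with
$|\xi(I)-\bar\xi|>\eps\Lambda/3$ is at most $9D\eta^2m2^m/(\eps\Lambda)^2$.
Both $m/\Lambda^2$ and $2^m/(\Lambda N_m)$ are bounded in terms of $\eps$ and
$R$. We may therefore choose $\eta$, depending only on $K,R,\eps$, so that this
number is at most $\eps^2\Lambda N_m/D$.

Fix an outcome with at least $((1-\eps)^2\kappa-\eps^2)\Lambda N_m/D$ good sets
satisfying $|\xi(I)-\bar\xi|\le\eps\Lambda/3$. On these sets $D\nu$ lies in an
interval of length $(w+2\eps/3)\Lambda$, so for large $m$ the function $\nu$
takes at most $(w+\eps)\Lambda/D$ values. The most frequent value gives
$\G$.\qed

The remaining task is to find the data for Lemma~\ref{flat} inside a random
bundle. Besides compactness, we use Birkhoff's ergodic theorem in this form:
the averages of the first $k$ terms of a stationary sequence of integrable
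random variables converge almost surely and in $L^1$.

\medskip
\noindent{\bf Proof of Theorem~\ref{lift}}:

Part (1) is contained in Lemma~\ref{entry}. For (2), fix
$\lambda'<\lambda_1<\lambda_2<\lambda$. Apply that lemma with error
$\lambda-\lambda_2$ to get constants $R,K_0$ and a map $\rho$ for each large
$n$. For $1\le i\le R$ define the up-set
\[
\U_i:=\{A:|A|>n/4,\ \rho(A)\ge i\}\cup\{A:|A|\ge3n/4\}.
\]
For a finite set $I$ of positive integers and $n$ large, let $\tau_i(I)$ be the
least $t$ with $W_t\cup y(I)\in\U_i$. By the lemma,
\begin{equation}\label{near}
\E\,|\{t:W_t\in\F_n,\ |t-\tau_i(\emptyset)|\le K_0\mbox{ for some }i\}|
\ge\lambda_2.
\end{equation}
For $x\notin I$ and $d\in\mathbb Z$ we record the variables
\begin{align*}
\partial_i(I,x)&:=\tau_i(I)-\tau_i(I\cup\{x\}),\\
g_i(I)&:=\tau_i(I)-\tau_{i-1}(I)\quad(\mbox{with }g_1(I):=\infty),\\
e_i(I,d)&:=\mbox{the indicator of }W_{\tau_i(I)+d}\cup y(I)\in\F_n.
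\end{align*}
They take values in the compact space $\{0,1,\ldots,\infty\}$.

Moving $y(Z)$ to the front of the random ordering leaves it uniform, as does
any fixed rearrangement of its last elements. Hence the law of $\tau_i(I)+|I|$
does not depend on $I$, and so $\E\,\partial_i(I,x)=1$. For the same reason,
any fixed finite set of our variables has the following symmetry when $n$ is
large.
\begin{quote}
$(*)$ Let $Z\subset\mathbb N$ be finite and let
$\phi\colon\mathbb N\to\mathbb N\setminus Z$ be an injection. Replacing every
$I$ by $Z\cup\phi(I)$ and every $x$ by $\phi(x)$ does not change the joint law.
\end{quote}

Pass to a subsequence of $n$ along which this countable array converges in
distribution. Until the last paragraph we work with the limit array, using the
same letters. It satisfies $(*)$. By Fatou's lemma $\E\,\partial_i(I,x)\le1$,
so these variables are almost surely finite. They are the increments of an
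order-preserving integer function $\sigma_i$ with $\sigma_i(\emptyset)=0$,
namely the limit of $\tau_i(\emptyset)-\tau_i(I)$.

For $i\ge2$ the identity
$g_i(I\cup\{x\})+\partial_i(I,x)=g_i(I)+\partial_{i-1}(I,x)$ survives in the
limit. So whether $g_i(I)$ is infinite does not depend on $I$. If it is
infinite, call $i$ a {\em leader}. Put
\[
k_i(I):=\sum_{|d|\le K}e_i(I,d)\ \mbox{ if $i$ is a leader},\qquad
k_i(I):=0\ \mbox{ otherwise}.
\]
The count in (\ref{near}) is a bounded continuous function of the array. In the
limit, each index is at a finite distance from the last leader at or before it.
So the count is at most the sum of $e_i(\emptyset,d)$ over all leaders $i$ and
all $d\in\mathbb Z$. By monotone convergence we can fix $K$ so that
$\E\sum_ik_i(\emptyset)>\lambda_1$.

\medskip
\noindent{\bf Claim 1}: As $\ell\to\infty$,
\[
\E\ave_{I,I'\subseteq[\ell]}|\sigma_i(I)-\sigma_i(I')|=o(\ell)
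\quad\mbox{and}\quad \E\,(\sigma_i([\ell])-\ell)^+=o(\ell).
\]

Drop the index $i$. By $(*)$ the sequence $\partial([j-1],j)$ is stationary, so
$\sigma([j])/j$ converges almost surely and in $L^1$ to some $\omega$. This
limit is unchanged by permutations of $\mathbb N$ with finite support. Hence
$\E\big|\sigma(I)-\omega|I|\big|$ depends only on $|I|$, and it is $o(\ell)$
uniformly for $|I|\le\ell$. The sizes of two random subsets of $[\ell]$ differ
by $O(\sqrt\ell)$ on average, so the first estimate follows.

For the second, return to finite $n$. Let $I,I'$ be disjoint $\ell$-sets, and
fix $d\ge1$. For $t\le\lceil3n/4\rceil$ the triples
\[
(W_t\cup y(I),\,W_{t+\ell},\,W_{t+\ell+d})\quad\mbox{and}\quad
(W_t\cup y(I),\,W_t\cup y(I'),\,W_{t+d}\cup y(I'))
\]
have the same law. Count the $t$ for which the first and third sets are in $\U$
and the second is not. This gives
\[
\E\min\{d,(\tau(\emptyset)-\tau(I)-\ell)^+\}
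=\E\min\{d,(\tau(I')-\tau(I))^+\}.
\]
Let $n\to\infty$ and then $d\to\infty$. We get
$\E(\sigma(I)-\ell)^+=\E(\sigma(I)-\sigma(I'))^+$. The right side is $o(\ell)$
by the previous paragraph, and Claim 1 holds.

\medskip
\noindent{\bf Claim 2}: There are nonnegative random variables $\kappa_i$ and
$w_{i,x}$ with the following property. Fix $\ell$, and put
$Z_j:=\{\ell+1,\ldots,\ell+j\}$ and $\Omega_i:=\{(i-1)k,\ldots,ik-1\}$. For
every $I\subseteq[\ell]$, as $k\to\infty$,
\[
\ave_{j\in\Omega_i}k_i(I\cup Z_j)\to\kappa_i,\qquad
\ave_{j\in\Omega_i}\big(\sigma_i(I\cup Z_j)-\sigma_i(Z_j)\big)
\to\sum_{x\in I}w_{i,x}\qquad\mbox{in }L^1.
\]

Fix $x$, and let $S_j$ consist of the first $j$ elements of
$\mathbb N\setminus\{x\}$. By $(*)$ the sequence $\partial_i(S_j,x)$ is
stationary. Let $w_{i,x}$ be the limit of its averages. It is unchanged by
finitely supported permutations that fix $x$. So the $L^1$ distance from
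$w_{i,x}$ to the average of the first $k$ terms stays the same if the sets
$S_j$ are built from any other sequence of distinct elements of
$\mathbb N\setminus\{x\}$. For $x\in[\ell]\setminus I$, use the sequence that
lists $I$ and continues with $\ell+1,\ell+2,\ldots$. It follows that
$\ave_{j<k}\partial_i(I\cup Z_j,x)\to w_{i,x}$ in $L^1$. By taking differences
the same holds for averages over $\Omega_i$. Adding the elements of $I$ one at
a time gives the second limit. The same argument for $k_i$, with no
distinguished $x$, gives the first, and Claim 2 holds.

\medskip
Put $\kappa:=\sum_i\kappa_i$. Then $\E\kappa>\lambda_1$, so the event
$\kappa>\lambda_1$ has positive probability. Also $\kappa_i=0$ unless $i$ is a
leader. Each $\sigma_i([\ell]\cup Z_j)-\sigma_i(Z_j)$ has the law of
$\sigma_i([\ell])$. So the two claims and convexity give
\begin{equation}\label{slope}
\E\Big(\sum_{x\le\ell}w_{i,x}-\ell\Big)^+=o(\ell).
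\end{equation}

Choose $0<\eps<1/4$ with $(1-\eps)^3(1-4\eps)\lambda_1-R\eps\ge\lambda'$, and
take $\eta$ from Lemma~\ref{flat}. Let $\ell:=Cm$, where
$C:=\lceil(4/\eps)(1+8R/(\eps\eta))^R\rceil$. Let $m$ be large, and then let
$k$ be large in terms of $m$. By (\ref{slope}), the two claims, $(*)$ and
Markov's inequality, the following hold together with probability as close to
$1$ as we wish.

\begin{description}
\item[(a)] For all $i$, $\sum_{x\le\ell}w_{i,x}\le(1+\eps)\ell$.
\item[(b)] For all $i$ and $I\subseteq[\ell]$, the first average in Claim 2 is
at least $(1-\eps)\kappa_i$, and the second is within $1$ of its limit.
\item[(c)] $\sum_i\ave_{j\in\Omega_i}\ave_{I,I'\subseteq[\ell]}
|\sigma_i(I\cup Z_j)-\sigma_i(I'\cup Z_j)|\le\eta^2m/2$.
\end{description}
Call an outcome {\em successful} if these hold and $\kappa>\lambda_1$. For
every large $m$, success has positive probability. Consider a successful
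outcome.

We select $m$ coordinates that have nearly the same effect on every $\sigma_i$.
By (a) and Markov's inequality, at least $\eps\ell/2$ elements $x\in[\ell]$
satisfy $\sum_i\kappa_iw_{i,x}\le(1+2\eps)\kappa$. Likewise at most
$\eps\ell/4$ elements have $w_{i,x}>8R/\eps$ for some $i$. Discard the latter
from the former, and sort the remaining vectors $(w_{i,x})_{i\le R}$ into boxes
of side $\eta$. By the choice of $C$, some box contains the vectors of a set
$Y$ of $m$ elements. With $\bar w_i:=\max_{x\in Y}w_{i,x}$ we have
\begin{equation}\label{types}
w_{i,x}\in[\bar w_i-\eta,\bar w_i]\ \mbox{ for }x\in Y,\qquad
\sum_i\kappa_i\bar w_i\le(1+3\eps)\kappa.
\end{equation}
If $B\subseteq[\ell]\setminus Y$ and $I,I'\subseteq Y$ are uniformly random,
then $B\cup I$ and $B\cup I'$ are each uniform in $2^{[\ell]}$. Compare both
with an independent uniform set. By (c) and the triangle inequality we can fix
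$B$ so that
\begin{equation}\label{base}
\sum_i\ave_{j\in\Omega_i}\ave_{I,I'\subseteq Y}
|\sigma_i(B\cup I\cup Z_j)-\sigma_i(B\cup I'\cup Z_j)|\le\eta^2m.
\end{equation}

Identify $Y$ with $[m]$. For each leader $i$ apply Lemma~\ref{flat} to the
levels $\lfloor m/2\rfloor+(i-1)\Lambda+1,\ldots,\lfloor m/2\rfloor+i\Lambda$,
the functions $I\mapsto\sigma_i(B\cup I\cup Z_j)$ for $j\in\Omega_i$, and the
sets
\[
T_j(I):=\{d-\sigma_i(B\cup I\cup Z_j):|d|\le K,\ e_i(B\cup I\cup Z_j,d)=1\}.
\]
Its hypotheses hold with $(1-\eps)\kappa_i$ and $\bar w_i$ in the roles of
$\kappa$ and $w$, by (b), (\ref{types}) and (\ref{base}). We get labeled
families $\G_i$ in disjoint ranges of levels. Let $\G$ be their union. Using
$1/z\ge2-z$ and (\ref{types}), we find
\[
\frac{|\G|}{N_m}\ge(1-\eps)^3\sum_i\frac{\kappa_i}{\bar w_i+\eps}-R\eps
\ge(1-\eps)^3(1-4\eps)\kappa-R\eps\ge\lambda'.
\]

It remains to return to finite $n$. Let $M:=\ell+Rk$. Consider the data
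consisting of the set of leaders and the values $\sigma_i(J)$ and $e_i(J,d)$
for $i\le R$, $J\subseteq[M]$ and $|d|\le K$. These data have countably many
possible values, so one value occurs together with success with positive
probability. Fix $Y$, $B$, $\G$ and the labels from one successful outcome with
this value. In dimension $n$, consider the event that the variables
$\tau_i(\emptyset)-\tau_i(J)$ and $e_i(J,d)$ take the fixed values, and that
$g_i(\emptyset)>2\max_{I\in\G}|t(I)|$ for each of the fixed leaders $i$. This
is an open condition on the array, so its probability is bounded away from $0$
for large $n$ in our subsequence. On this event put
\[
\psi(I):=W_{\tau_i(\emptyset)+t(I)}\cup y(B\cup Z_{j(I)})
\qquad\mbox{for }I\in\G_i.
\]
These sets are disjoint from $y(Y)$. Since $t(I)\in T_{j(I)}(I)$, we have
$y(I)\cup\psi(I)\in\F_n\cap\Gamma_M$. Suppose that $I\subseteq I'$ with
$I\in\G_i$ and $I'\in\G_{i'}$, so that $i\le i'$. If $i=i'$, the labels agree
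and $\psi(I)=\psi(I')$. If $i<i'$, then $j(I)<j(I')$, and
$\tau_{i'}(\emptyset)-\tau_i(\emptyset)\ge g_{i'}(\emptyset)>t(I)-t(I')$.
Again $\psi(I)\subseteq\psi(I')$. Thus $\F_n\cap\Gamma_M$ contains a lift of
$\G$.\qed

\section{Further Research}

Our theorems express the answers in terms of the extremal constants $\pi_f$,
but they do not evaluate these constants. Even $\pi(\D_2)$ is unknown. The
exponent $\theta(P)$ should be more accessible, as the diamond shows. In
particular, when $P$ is connected and $\pi(P)=e(P)$, we do not know whether
$\theta(P)$ always equals the explicit exponent proposed in~\cite{GNPV}.

The passage to a limit in Section 5 gives no rate for the error term in
Theorem~\ref{count}. It would be interesting to know whether the number of
$P$-free families is at most $2^{(1+O(n^{-c}))\La(n,P)}$ for some $c=c(P)>0$.

Finally, we have left out the critical cases $q=\Theta(n^{-\alpha_i})$ in
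Theorem~\ref{random} and $c=c_x$ in Theorem~\ref{super}. When
$q=zn^{-\alpha_i}$, our bounds place $X/(qN)$ asymptotically between
$\pi_{\alpha_i}$ and $\pi_{\alpha_{i+1}}$. We expect it to converge in
probability to a continuous function of $z$.

\begin{thebibliography}{99}\small

\bibitem{ALS} J. Ai, M. Liu and Z. Song, Forbidden graded posets in middle
levels: supersaturation, enumeration and randomness, arXiv:2610.28413.

\bibitem{BGW} J. Balogh, R. I. Garcia and M. C. Wigal, On the number of
$P$-free set systems for tree posets $P$, arXiv:2405.09635.

\bibitem{BMS} J. Balogh, R. Morris and W. Samotij, Independent sets in
hypergraphs, {\em J. Amer. Math. Soc.} 28 (2015), 669--709.

\bibitem{BMT} J. Balogh, R. Mycroft and A. Treglown, A random version of
Sperner's theorem, {\em J. Combin. Theory Ser. A} 128 (2014), 104--110.

\bibitem{CM} M. Collares and R. Morris, Maximum-size antichains in random
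set-systems, {\em Random Structures Algorithms} 49 (2016).

\bibitem{CG} D. Conlon and W. T. Gowers, Combinatorial theorems in sparse
random sets, {\em Ann. of Math.} 184 (2016).

\bibitem{DG} A. P. Dove and J. R. Griggs, Packing posets in the Boolean
lattice, {\em Order} 32 (2015).

\bibitem{EIL} D. Ellis, M.-R. Ivan and I. Leader, Tur\'an densities for
daisies and hypercubes, {\em Bull. London Math. Soc.} 56 (2024).

\bibitem{EFR} P. Erd\H os, P. Frankl and V. R\"odl, The asymptotic number of
graphs not containing a fixed subgraph and a problem for hypergraphs having no
exponent, {\em Graphs Combin.} 2 (1986).

\bibitem{GNPV} D. Gerbner, D. T. Nagy, B. Patk\'os and M. Vizer,
Supersaturation, counting, and randomness in forbidden subposet problems,
{\em Electron. J. Combin.} 28(1) (2021), P1.40.

\bibitem{GLL} J. R. Griggs, W.-T. Li and L. Lu, Diamond-free families,
{\em J. Combin. Theory Ser. A} 119 (2012), 310--322.

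\bibitem{GMT} D. Gr\'osz, A. Methuku and C. Tompkins, An upper bound on the
size of diamond-free families of sets, {\em J. Combin. Theory Ser. A} 156
(2018).

\bibitem{JLSY} T. Jiang, S. Longbrake, S. Spiro and L. Yepremyan, Tree posets:
supersaturation, enumeration, and randomness, arXiv:2406.11999.

\bibitem{JLY} T. Jiang, S. Longbrake and L. Yepremyan, On the number of
families avoiding a subposet, preprint, 2026.

\bibitem{KN} G. O. H. Katona and D. T. Nagy, Incomparable copies of a poset in
the Boolean lattice, {\em Order} 32 (2015).

\bibitem{Kle} D. Kleitman, On Dedekind's problem: the number of monotone
Boolean functions, {\em Proc. Amer. Math. Soc.} 21 (1969).

\bibitem{LM} L. Lu and K. G. Milans, Set families with forbidden subposets,
{\em J. Combin. Theory Ser. A} 136 (2015).

\bibitem{Lub} D. Lubell, A short proof of Sperner's lemma, {\em J. Combin.
Theory} 1 (1966), 299.

\bibitem{Mer} A. M\'eroueh, Lubell mass and induced partially ordered sets,
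arXiv:1506.07056.

\bibitem{MP} A. Methuku and D. P\'alv\"olgyi, Forbidden hypermatrices imply
general bounds on induced forbidden subposet problems, {\em Combin. Probab.
Comput.} 26 (2017).

\bibitem{MS} R. Morris and D. Saxton, The number of $C_{2\ell}$-free graphs,
{\em Adv. Math.} 298 (2016).

\bibitem{Sch} M. Schacht, Extremal results for random discrete structures,
{\em Ann. of Math.} 184 (2016).

\bibitem{Tom} C. Tompkins, An improved lower bound for diamond-free families,
arXiv:2607.09497.

\bibitem{Val} L. G. Valiant, Short monotone formulae for the majority
function, {\em J. Algorithms} 5 (1984).

\end{thebibliography}
\end{document}
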